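\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,8in}]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sT}{\mathsf T}
\newcommand{\sF}{\mathsf F}
\newcommand{\sK}{\mathsf K}
\newcommand{\eng}{\mathfrak E}
\newcommand{\mm}{\mathfrak m}
\title{Classification of Stationary Measures and the Speed Process for Multispecies Half-Line ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine all stationary measures of the multispecies ASEP on the positive half-line, with an arbitrary reservoir at the boundary, and prove convergence to them. For signed colors reflected at the boundary, we construct the stationary measure with prescribed densities by a queueing procedure. We then show that the half-space ASEP speed process exists almost surely and identify its law. In particular, we prove the three conjectures of Bufetov and Tian.
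\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Overview}

The stationary measures of the asymmetric simple exclusion process (ASEP) on the integer line were classified by Liggett \cite{Lig76}. Convergence from any initial condition with a density was proved in \cite{BM}. On the half-line, Liggett \cite{Lig75} found a family of stationary measures, later studied through the matrix ansatz \cite{SW,BW}. Das, Sorensen and Yang \cite{DSY} record the half-line classification as open, even for one species. They solve the analogous problem for half-space geometric last-passage percolation, whose stationary measures were constructed in \cite{BC,DZ}.

With several species, the stationary measures on the line are given by matrix products, multiline queues and vertex models \cite{FM,PEM,Mar,ANP}. They describe the joint law of the asymptotic speeds of the particles, known as the speed process \cite{AAV,ACG}. Second-class particles on the half-line were studied in \cite{Buf,Chen}.

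The closest work to ours is that of Bufetov and Tian \cite{BT}. They treat a boundary that injects the strongest color at rate $\alpha$. Their main theorem constructs a stationary measure for all densities $\max(1/2,1-\alpha)<\rho_1<\dots<\rho_r<1$, using reflected double rows called engines. They also compute its two-site marginal for two species. For $q=0$ and $\alpha\le1$ they state three conjectures: local equilibrium at the boundary, almost sure existence of speeds, and a formula for the joint law of the first two speeds.

We strengthen their main theorem in two directions. Theorems~\ref{thm:class} and~\ref{thm:conv} find \emph{all} stationary measures, for an arbitrary reservoir, and prove convergence to them. Theorem~\ref{thm:engine} extends the engines to signed colors and a two-parameter reflecting boundary. The signed measures give the entire law of the speed process (Theorem~\ref{thm:speed}), and the three conjectures follow.

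Our results have three limitations. For a general reservoir, the stationary measures are characterized but not given by a formula. For the reflecting boundary, we assume that the reverse rate $\gamma$ is at most $\alpha$. The closed two-site formulas are for $\gamma=0$. The paper \cite{BT} mentions related work in progress by Aggarwal, Corwin, He, Hegde and Wheeler. We have not seen it, and it may overlap with Section~\ref{sec:engine}.

\subsection{The classification of stationary measures}

Fix $q\in[0,1)$ and put $p=1/(1-q)$. Colors are integers, and smaller colors are stronger. Colors $a,b$ at sites $x,x+1$ are exchanged at rate $p$ if $a<b$ and at rate $qp$ if $a>b$. This is the dynamics of \cite{BT} sped up by the factor $p$. Write $\bar\rho=1-\rho$ and $J(\rho)=\rho\bar\rho$. A set of colors \emph{has density} $\rho$ if the fraction of $[1,n]$ that it occupies tends to $\rho$ in probability.

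Given $\alpha>0$ and $\gamma\ge0$, let $\rho_L$ be the smallest root in $(0,1]$ of $\alpha\bar\rho-\gamma\rho=J(\rho)$. Set
\[
\rho_*=\min(\rho_L,\tfrac12),\qquad \hat\alpha=1-2\rho_*,\qquad
\mathcal D=\{\rho_*\}\cup(1-\rho_*,1].
\]
Let $\Phi(\lambda)=\lambda$ for $\lambda>1-\rho_*$ and $\Phi(\lambda)=\rho_*$ otherwise. Note that $J$ maps $\mathcal D$ bijectively onto $[0,J_*]$, where $J_*=J(\rho_*)$.

In the \emph{reservoir process} the colors are $0,1,\dots,r$. The color at site $1$ is replaced by $k$ at rate $\alpha_k\ge0$, and we assume only that $\alpha_0>0$. For $1\le k\le r$, the \emph{threshold} $\one\{\eta<k\}$ is a one-species ASEP with injection rate $\alpha=\sum_{i<k}\alpha_i$ and ejection rate $\gamma=\sum_{i\ge k}\alpha_i$. Let $\mathcal D_k$ and $\Phi_k$ correspond to these rates.

\begin{theorem}\label{thm:class}
Let $\rho_1\le\dots\le\rho_r$ with $\rho_k\in\mathcal D_k$. The reservoir process has exactly one stationary measure $\mu^{\rho_1,\dots,\rho_r}$ under which the colors $<k$ have density $\rho_k$ for every $k$. These measures are precisely the extremal stationary measures.
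\end{theorem}

\begin{theorem}\label{thm:conv}
Assume one of the following.
\begin{enumerate}
\item[(i)] Under the initial law, the colors $<k$ have density $\lambda_k$ for every $k$.
\item[(ii)] Initially the colors $<k$ occupy exactly $[1,n_k]$, where $n_k/T\to2\lambda_k-1\in[0,1]$.
\end{enumerate}
Then the law at time $T$ converges locally to $\mu^{\Phi_1(\lambda_1),\dots,\Phi_r(\lambda_r)}$ as $T\to\infty$. If the process is started at time $-T$ with fixed Poisson clocks, its configuration at time $0$ converges locally in probability.
\end{theorem}

The model of \cite{BT} has $\alpha_0=\alpha$ and all other rates zero, so $\rho_*=\min(\alpha,1/2)$. Their colors $1,\dots,r,0$ are our $0,\dots,r-1,r$. Their measures are stationary with densities $\rho_k$, so they agree with ours. For $\alpha>1/2$, the list also contains a family with $\rho_1=1/2$ that does not appear in \cite{BT}. Part (ii) with $r=2$ and $q=0$ proves \cite[Conjecture~6.10]{BT}.

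\subsection{The signed stationary measure construction}

Let $\alpha>0$ and $0\le\gamma\le\alpha$. In the \emph{reflecting process} the colors are $-r,\dots,r$. The color at site $1$ changes sign at rate $\alpha$ if it is positive and at rate $\gamma$ if it is negative. Equivalently, we apply at rate $\alpha$ the kernel $\sF$, which changes the sign of a positive color surely and that of a negative color with probability $\gamma/\alpha$.

For $1-\rho_*<\rho<1$, put $\omega=\bar\rho/\rho$. Let $a_\pm$ be the roots of $\alpha a^2-(1-\alpha+\gamma)a-\gamma$, so that $a_+=\bar\rho_L/\rho_L$ and $-1<a_-\le0$. With $(z;q)_\infty=\prod_{j\ge0}(1-zq^j)$, define \emph{boundary weights} $w_n$ by
\begin{equation}\label{eq:gen}
\sum_{n\ge0}w_nz^n=\frac{(a_+\omega;q)_\infty(a_-\omega;q)_\infty}{(a_+\omega z;q)_\infty(a_-\omega z;q)_\infty}.
\end{equation}
They are absolutely summable with sum one. Replacing $z$ by $qz$ in \eqref{eq:gen} shows that, with $w_{-1}=0$,
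\begin{equation}\label{eq:rec}
\alpha\rho^2(1-q^{n+1})w_{n+1}=(1-\alpha+\gamma)\rho\bar\rho\,w_n+\gamma\bar\rho^2w_{n-1}.
\end{equation}
Hence $w_n\ge0$ if $\alpha\le1+\gamma$. For larger $\alpha$, sampling $n$ means summing against the signed weights.

A \emph{carrier} is a finite multiset of colors. To \emph{serve} an input color, draw $R\ge1$ with $\PP(R>j)=q^j$. If the $R$th smallest element of the carrier exists and is smaller than the input, it is emitted and the input takes its place. Otherwise the input is emitted.

\begin{definition}\label{def:engine}
The engine $\eng^N_m$ with parameter $\rho=\rho_m$ acts on words of length $N$ in the \emph{inner} colors $|a|<m$. It has three stages, and all random choices are independent.
\begin{enumerate}
\item \emph{Usual row.} An initially empty carrier reads sites $N,\dots,1$. With probability $\rho$ it serves the input. Otherwise it absorbs the input and emits $m$.
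\item \emph{Boundary.} Remove any element from the carrier, apply $\sF$ to it, and serve the result with the remaining carrier. Put the emitted color into a new return carrier. Repeat until the old carrier is empty. Then add $n$ copies of $m$ to the return carrier, with weight $w_n$.
\item \emph{Return row.} The return carrier reads the output of the usual row at sites $1,\dots,N$. With probability $\rho$ it serves the input, with ``largest'' and ``larger'' in place of ``smallest'' and ``smaller''. Otherwise it absorbs the input and emits $-m$.
\end{enumerate}
\end{definition}

For $\gamma=0$, the boundary stage replaces each element $a$ by $-|a|$. If also $\alpha\le1$, merging the nonpositive colors gives the engines of \cite{BT}.

\begin{theorem}\label{thm:engine}
Let $1-\rho_*<\rho_1<\dots<\rho_r<1$. Starting from the all-zero configuration, the local limits $\eng_m=\lim_N\eng_m^N$ can be applied successively, and
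\[
\nu^{\rho_1,\dots,\rho_r}=\delta_{\mathbf0}\,\eng_1\cdots\eng_r
\]
is a probability measure. It is the unique stationary measure of the reflecting process under which, for each $k\ge1$, the colors $\ge k$ and the colors $\le-k$ both have density $\bar\rho_k$.
\end{theorem}

\subsection{The first two sites of the signed stationary measure}

Let $\gamma=0$ and $r=2$. Set
\[
j_k=\frac{J(\rho_k)}\alpha,\quad \delta=\rho_2-\rho_1,\quad \theta=\rho_2+q\bar\rho_2,\quad
\phi=\bar\rho_1+q\rho_1,\quad \tau=\theta+(1-q)\alpha .
\]
Let $\eta\sim\nu^{\rho_1,\rho_2}$. Merging its nonpositive colors gives $\mu^{\rho_1,\rho_2}$, by Theorem~\ref{thm:class}. Therefore \cite[Theorem~1.4]{BT} gives, with $\bar\theta=1-\theta$,
\begin{equation}\label{eq:BT}
\begin{gathered}
\PP(\eta_1\ge k)=j_k,\qquad \PP(\eta_1,\eta_2\ge k)=j_k^2,\qquad
\PP(\eta_2\ge k)=j_k\bigl(q+(1-q)(\alpha+j_k)\bigr),\\
\PP(\eta_1=2,\eta_2=1)=(j_1-j_2)(j_2+\bar\theta j_1),\qquad
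\PP(\eta_1=1,\eta_2=2)=(j_1-j_2)(\theta\bar\theta j_1+qj_2).
\end{gathered}
\end{equation}
We compute the probabilities that involve negative colors.

\begin{theorem}\label{thm:two}
For $0\le q<1$ and $\alpha>0$, we have $\PP(\eta_x\le-k)=\bar\rho_k$ and
\begin{align*}
\PP(\eta_1\le-1,\eta_2=-2)&=\bar\rho_1\bar\rho_2,\\
\PP(\eta_1\ge1,\eta_2=-2)&=j_1\bar\rho_2,\\
\PP(\eta_1=-2,\eta_2\le-1)&=\bar\rho_2(\bar\rho_2+\delta\phi),\\
\PP(\eta_1=-2,\eta_2\ge1)&=\bar\rho_2j_1\tau,\\
\PP(\eta_1=2,\eta_2\le-1)&=j_2\bar\rho_2+\delta(j_2\phi+\bar\theta j_1),\\
\PP(\eta_1\le-1,\eta_2=2)&=\bar\rho_2j_2\tau+q\delta j_2
 +\delta\bar\theta\bigl[\phi(\rho_2-j_2)+j_1\bigl(\tau+(1-q)(\rho_1+\rho_2-1)\bigr)\bigr].
\end{align*}
Setting $\rho_1=\rho_2$ in these formulas gives the corresponding probabilities for one engine.
\end{theorem}

Together with \eqref{eq:BT}, this determines all $25$ two-site probabilities.

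\subsection{The half-space speed process}

Run the reflecting dynamics from $\eta_0(x)=x$, and extend it to $\mathbb Z^*=\mathbb Z\setminus\{0\}$ by $\eta_t(-x)=-\eta_t(x)$. Let $X_i(t)=\eta_t^{-1}(i)$ be the position of color $i$.

\begin{theorem}\label{thm:speed}
Let $0\le q<1$, $\alpha>0$ and $0\le\gamma\le\alpha$. Almost surely, the limit
\[
U_i=\lim_{t\to\infty}X_i(t)/t
\]
exists for every $i$ and satisfies $|U_i|<1$. If $\hat\alpha>0$, then also $|U_i|>\hat\alpha$. For $\hat\alpha<u_1<\dots<u_r<1$ and $\rho_k=(1+u_k)/2$,
\[
\bigl(\operatorname{sgn}(U_i)\cdot\#\{k:|U_i|>u_k\}\bigr)_{i\ge1}\sim\nu^{\rho_1,\dots,\rho_r}.
\]
\end{theorem}

This determines the law of $(U_i)_{i\ge1}$, and the case $q=\gamma=0$ proves \cite[Conjecture~1.5]{BT}. For $\gamma=0$, Theorem~\ref{thm:two} then gives the law of $(U_1,U_2)$ for every $q$ and $\alpha$.

\begin{corollary}\label{cor:A}
For $q=\gamma=0$, the law of $(U_1,U_2)$ is the one stated in \cite[Conjecture~A.1]{BT}.
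\end{corollary}

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects the coupling tools and a flux estimate. Section~\ref{sec:class} proves Theorems~\ref{thm:class} and~\ref{thm:conv}. Sections~\ref{sec:engine}, \ref{sec:two} and~\ref{sec:speed} prove Theorems~\ref{thm:engine}, \ref{thm:two} and~\ref{thm:speed}, respectively. Appendix~\ref{app} proves Corollary~\ref{cor:A}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic coupling and height functions}

All processes use the same Poisson clocks, defined for $t\in\mathbb R$. On each bond, a clock of rate $p$ puts the two colors in decreasing order, and a clock of rate $qp$ puts them in increasing order. The boundary has its own clocks.

We use two kinds of $\{0,1\}$-valued processes. The \emph{half-line process} has injection rate $\alpha$ and ejection rate $\gamma$. The \emph{mirror process} is the exclusion process on $\mathbb Z^*$ in which opposite bonds share their clocks, and the central bond has rate $\alpha$ to the right and $\gamma$ to the left. A threshold $\one\{\eta<k\}$ of the reflecting process, extended to $\mathbb Z^*$, is a mirror process.

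Number the bonds by integers, giving the boundary or central bond the number $0$. The height function $h(x,t)$ lives on bonds. From left to right it drops by one across each particle. In time it changes by the net number of particles crossing the bond to the right. The \emph{boundary flow} is $I(t)=h(0,t)-h(0,0)$. The \emph{step at $n$} is the configuration occupied exactly to the left of bond $n$. Its height function is the largest one with a given value at $n$.

The following facts are standard.
\begin{enumerate}
\item[(M)] The order of configurations and the order of height functions are preserved. This remains true if the larger process has additional injection clocks.
\item[(F)] There is $c_0$ such that, outside an event of probability $Ce^{-t}$, the height $h(x,s+t)$ is determined by the heights at time $s$ and the clocks within distance $c_0t$ of $x$. In particular, (M) can be applied within this window.
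\item[(X)] A clock can move a discrepancy between two processes $\sigma,\xi$ by one site, annihilate two adjacent discrepancies of opposite signs, or destroy one at the end of the half-line. So if $\sigma$ starts from a step, the sites with $\sigma>\xi$ always lie to the left of those with $\sigma<\xi$. On the half-line, $I^\sigma-I^\xi$ changes only when a discrepancy is destroyed at site $1$, and it then changes by $\xi(1)-\sigma(1)$.
\end{enumerate}

For $0\le\rho<1$, the Bernoulli measure $\pi^\rho$ is stationary for the half-line process with injection rate $\alpha_\rho=\rho+\gamma\rho/\bar\rho$ and ejection rate $\gamma$. We have $\alpha_\rho\le\alpha$ exactly when $\rho\le\rho_L$.

A \emph{stationary solution} is a process on $t\in\mathbb R$ that is driven by the clocks, is jointly stationary with them, and is independent of the future clocks at each time. Every stationary measure gives one. We realize several solutions together by making them conditionally independent given the clocks. A solution \emph{has current} $J$ if $I(t)/t\to J$ in $L^1$. For a stationary measure $\mu$, put $\mathcal J(\mu)=\EE_\mu I(1)$.

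\subsection{A flux estimate}

Put $g(v)=\max_{0\le\rho\le1}(J(\rho)-\rho v)$, so that $g(v)=(1-v)^2/4$ for $|v|\le1$. The next lemma is a quantitative one-block estimate, proved by the entropy method of \cite{GPV}.

Consider the half-line process or one half of the mirror process, started from any law. Let $T\ge1$ and $0\le s<t\le T$, and let $x,y$ be bonds in that half with $|x|,|y|\le KT$. Put $L=\lceil T^{4/5}\rceil$ and $\ell=\lceil T^{1/5}\rceil$. Choose a uniform point on the segment from $(y,s)$ to $(x,t)$. Then choose uniformly one of the $L$ nearest sites on the side away from the boundary. Let $\mm$ be the law of the fraction of occupied sites, at the chosen time, in the block of length $\ell$ that starts at this site and extends away from the boundary.

\begin{lemma}\label{lem:flux}
With a constant depending only on $K$ and the rates,
\[
\EE[h(x,t)-h(y,s)]=\int\bigl((t-s)J(\rho)+(y-x)\rho\bigr)\,\mm(d\rho)+O(T^{4/5}).
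\]
In particular,
\begin{equation}\label{eq:upper}
\EE[h(x,t)-h(y,s)]\le(t-s)\,g\Bigl(\frac{x-y}{t-s}\Bigr)+O(T^{4/5}).
\end{equation}
For the mirror process, \eqref{eq:upper} also holds when $x$ and $y$ have opposite signs.
\end{lemma}

\begin{proof}
We treat the positive half; the negative half is symmetric. Let $\mu_u$ be the law on $[1,N]$ at time $u$, where $N=\lceil(K+5)T\rceil$. It solves the forward equation of a chain with the exclusion exchanges and with flips at the two end sites. The flip rates are conditional expectations of the true rates, so they are bounded. By approximation we may assume that $\mu_u$ has full support.

Let $c(\xi,\xi')$ be the rates of this chain. The inequality $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$ gives
\[
\frac d{du}\sum_\xi\mu_u\log\mu_u\le\sum_{\xi,\xi'}c(\xi,\xi')\Bigl[\mu_u(\xi')-\mu_u(\xi)-\bigl(\sqrt{\mu_u(\xi')}-\sqrt{\mu_u(\xi)}\bigr)^2\Bigr].
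\]
The bond $(z,z+1)$ contributes $\EE[\xi(z+1)-\xi(z)]$ to the linear terms. These contributions telescope, so the linear terms sum to $O(1)$. The entropy varies by at most $N\log2$. Let $\epsilon_z(u)$ be the total variation distance between $\mu_u$ and its image under the exchange of $z$ and $z+1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:eps}
\int_0^T\sum_z\epsilon_z(u)^2\,du\le CT.
\end{equation}

Let $\bar\xi$ be the density of the block $[z,z+\ell-1]$. Any two distinct sites of the block can be moved to $z,z+1$ by adjacent exchanges, using each bond at most twice. Hence
\begin{equation}\label{eq:block}
\bigl|\EE\,\xi(z)\xi(z+1)-\EE\,\bar\xi^{\,2}\bigr|\le\frac1\ell+2\sum_{z\le z'<z+\ell-1}\epsilon_{z'}.
\end{equation}

Now average $h$ over the $L$ bonds to the right of the current point of the segment, interpolating linearly in space. This changes $h$ by $O(L)$. The mean flow across $(z,z+1)$ has rate
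\[
\EE[p\,\xi(z)-qp\,\xi(z+1)-\xi(z)\xi(z+1)].
\]
The spatial derivative of the averaged height is minus the average occupation. Integrate the mean of the averaged height along the segment. Use \eqref{eq:block} for the quadratic term, and replace $\xi(z)$ by $\bar\xi$ in the linear terms. By \eqref{eq:eps}, the total error is
\[
O\bigl(L+T\ell/L+T/\ell+T\ell L^{-1/2}\bigr)=O(T^{4/5}).
\]
For the last assertion, split the segment where it crosses the center.
\end{proof}

For a stationary measure $\mu$, let $\mm_T$ be the law $\mm$ for $x=y=0$, $s=0$ and $t=T$. Lemma~\ref{lem:flux} gives
\begin{equation}\label{eq:mean}
\mathcal J(\mu)=\lim_{T\to\infty}\int J\,d\mm_T .
\end{equation}

\begin{lemma}\label{lem:regular}
If $\mm_T\to\delta_\rho$, then $\mu$ has density $\rho$ on that half, and its stationary solution has current $J(\rho)$.
\end{lemma}

\begin{proof}
The density on the first $L$ sites is an average of block densities, up to $O(\ell/L)$. This proves the first claim. By the ergodic theorem, $I(t)/t$ converges in $L^1$ to an invariant function. Conditioning $\mu$ on an invariant set of positive measure gives a stationary measure $\mu'\le C\mu$. Its laws $\mm_T$ also converge to $\delta_\rho$, so $\mathcal J(\mu')=J(\rho)$. The invariant function is therefore constant.
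\end{proof}

\begin{lemma}\label{lem:bern}
Let a half-line or full-line ASEP have law $\pi^\rho$ at all times. For $t\ge1$ and $|x|\le Kt$,
\[
\EE\,|h(x,t)-h(0,0)-tJ(\rho)+\rho x|\le C\sqrt t .
\]
\end{lemma}

\begin{proof}
The expression inside the absolute value has mean zero. Let $\bar h(s)$ be the average of $h(z,s)$ over $1\le z\le\lceil t\rceil$. By independence of the sites, $h(x,s)-\bar h(s)$ has variance $O(t)$. The increment $\bar h(t)-\bar h(0)$ is a martingale of variance $O(1)$ plus the time integral of the averaged flow rate. That rate has variance $O(1/t)$ at each time, so its integral has variance $O(t)$.
\end{proof}

\subsection{The Hecke algebra}

Let $\sT_x$ exchange the colors $a,b$ at $x,x+1$, surely if $a<b$ and with probability $q$ if $a>b$. Let $\sF$ act at the first site. Products of kernels are read from left to right. The reflecting process has generator
\[
\mathcal L=\alpha(\sF-1)+p\sum_{x\ge1}(\sT_x-1).
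\]
These kernels represent the Hecke algebra of type B; see \cite{Buf,He}. We use three consequences.
\begin{enumerate}
\item[(H1)] $\sT_x^2=(1-q)\sT_x+q$ and $\alpha\sF^2=(\alpha-\gamma)\sF+\gamma$.
\item[(H2)] Suppose that two products of these kernels, applied to the word $(1,2,3,\dots)$, only exchange increasing pairs and flip positive colors, and that they give the same word. Then the products are equal, since they are reduced expressions of one signed permutation.
\item[(H3)] If $\eta_0(x)=x$, then $\eta_t$ and $\eta_t^{-1}$ have the same law. This is color-position symmetry: the anti-involution that fixes the generators also fixes $e^{t\mathcal L}$ \cite{Buf}.
\end{enumerate}

\section{Classification and convergence}\label{sec:class}

We squeeze a given process between two stationary solutions, as is usual in such problems; see \cite{DSY} and \cite[Section~6.2]{BT}. Those works rely on geodesics, which are not available for $q>0$. We instead insert a step process between the two processes being compared. By (X), the boundary flows alone then decide the order.

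Until Subsection~\ref{sub:proofs} we consider the one-species half-line process.

\subsection{Existence of stationary solutions}

By (M), the process started empty at time $-T$ increases with $T$ to the \emph{minimal solution}. The process started full decreases to the \emph{maximal solution}.

\begin{lemma}\label{lem:exist}
For each $\rho\in\mathcal D$ there is a stationary solution $\xi^\rho$ with density $\rho$ and current $J(\rho)$. For $\rho=\rho_*$ and $\rho=1$, we may take the minimal and the maximal solution.
\end{lemma}

\begin{proof}
In each case we show that $\mm_T\to\delta_\rho$ and apply Lemma~\ref{lem:regular}.

Let $1-\rho_*<\rho<1$. Start from $\pi^\rho$ and let $\mu$ be a limit point of the time averages of the law. Compare with the process that has the same initial condition and injection rate $\alpha_\rho$.
\begin{itemize}
\item If $\rho\le\rho_L$, then (M) gives $\mu\ge\pi^\rho$ stochastically and $\mathcal J(\mu)\ge J(\rho)$. So the limit points of $\mm_T$ live on $[\rho,1]$. On this interval, $J$ has its unique maximum at $\rho$.
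\item If $\rho>\rho_L$, then $\mu\le\pi^\rho$ and $\mathcal J(\mu)\le J(\rho)$. Also $\mu\ge\pi^{\rho_L}$, because $\pi^{\rho_L}$ is stationary. So the limit points live on $[\rho_L,\rho]$. On this interval, $J$ has its unique minimum at $\rho$.
\end{itemize}
In both cases, \eqref{eq:mean} forces $\mm_T\to\delta_\rho$.

Since $\mathcal J(\mu)=\alpha-(\alpha+\gamma)\mu(\xi(1)=1)$, the minimal solution has the largest mean current. By the first part, this is at least $J_*$. If $\rho_L\ge1/2$, then $J_*=\max J$. If $\rho_L<1/2$, the minimal solution is dominated by $\pi^{\rho_L}$, and $J_*$ is the maximum of $J$ on $[0,\rho_L]$. Again \eqref{eq:mean} gives $\mm_T\to\delta_{\rho_*}$. Finally, the maximal solution dominates all the solutions above, so for it $\mm_T\to\delta_1$.
\end{proof}

By (X), the empty initial condition gives the largest boundary flow and the full one gives the smallest. So every current lies in $[0,J_*]$, and uniformly in the initial condition,
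\begin{equation}\label{eq:cap}
\EE I(t)\le J_*t+o(t).
\end{equation}

\subsection{Step initial conditions}

\begin{lemma}\label{lem:step}
Start from the step at $n$, where $n/T\to u\ge0$. Then, in $L^1$,
\[
\frac{I(T)}T\longrightarrow\max_{1-\rho_*\le\rho\le1}\bigl(J(\rho)-\bar\rho u\bigr).
\]
\end{lemma}

\begin{proof}
Normalize by $h(n,0)=0$, so that $h(0,T)=n+I(T)$. This height dominates that of $\xi^\rho$ with the same normalization. For each $\rho\in(1-\rho_*,1]$, Lemma~\ref{lem:exist} therefore bounds $h(0,T)/T$ from below by a variable that converges in $L^1$ to $J(\rho)+\rho u$. It remains to prove the matching upper bound for the mean.

If $u\ge\hat\alpha$, this is \eqref{eq:upper}, because the maximum defining $g(-u)$ is attained in $[1-\rho_*,1]$. If $u<\hat\alpha$, use \eqref{eq:upper} up to time $s=uT/\hat\alpha$ and \eqref{eq:cap} afterwards. This gives
\[
\EE h(0,T)\le sJ_*+(1-\rho_*)n+(T-s)J_*+o(T),
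\]
as required.
\end{proof}

Consider a family of processes, the $T$th of which starts at time $-T$. Suppose that $I(sT)/T\to\psi(s)$ in probability for all $s$ near $0$, where $\psi$ is deterministic and differentiable at $0$. We call $\psi'(0)$ the \emph{terminal current} of the family.

A stationary solution with current $J$ has terminal current $J$. For steps with $n/T\to u\in[0,1]$, Lemma~\ref{lem:step} gives
\[
\psi(s)=\max_{1-\rho_*\le\rho\le1}\bigl((1+s)J(\rho)-\bar\rho u\bigr)+\text{const}.
\]
The maximizer is unique, so the terminal current is $J(\Phi(\frac{1+u}2))$. Every value in $(0,J_*)$ arises in this way.

\subsection{The terminal current determines the configuration}

\begin{proposition}\label{prop:key}
If a family $\xi$ has terminal current $J(\rho)$ with $\rho\in\mathcal D$, then $\xi_0\to\xi_0^\rho$ locally in probability. In particular, $\xi^\rho_0$ is a function of the clocks before time $0$.
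\end{proposition}

\begin{proof}
Fix $k$. Here ``with high probability'' means with probability tending to one as $T\to\infty$.

\emph{Comparison with a step.} Let $\sigma$ be a step family with terminal current $J'$.

Suppose that $J'>J(\rho)$. For small $\varepsilon$, with high probability $I^\sigma-I^\xi$ increases over $[-\varepsilon T,0]$. So at some time before $0$ we have $\sigma(1)<\xi(1)$. By (X), no site with $\sigma>\xi$ exists at that time or later. Hence $\sigma_0\le\xi_0$.

Suppose that $J'<J(\rho)$. With high probability, $I^\sigma-I^\xi$ decreases by more than $k$ over $[0,\varepsilon T]$. So more than $k$ sites have $\sigma_0>\xi_0$. All discrepancies of the other sign lie to their right. Hence $\sigma_0\ge\xi_0$ on $[1,k]$.

\emph{Comparison of two families.} Given two families with different terminal currents, insert a step family whose terminal current lies between them. With high probability, the family with the larger terminal current is the smaller one on $[1,k]$. In particular, $\xi^{\rho'}\le\xi^{\rho''}$ almost surely whenever $J(\rho')>J(\rho'')$.

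\emph{Continuity.} For this ordered pair, discrepancies are destroyed at mean rate $J(\rho')-J(\rho'')$. Consider the following clock pattern during $[0,1]$: an injection, then the rate-$p$ clocks of bonds $1,\dots,k-1$ in order, all repeated $k$ times, with no other clock affecting $[1,k]$. It has positive probability and fills $[1,k]$ in both processes. So it destroys any discrepancy initially in $[1,k]$, and
\begin{equation}\label{eq:lip}
\PP\bigl(\xi_0^{\rho'}\ne\xi_0^{\rho''}\text{ on }[1,k]\bigr)\le C_k\bigl(J(\rho')-J(\rho'')\bigr).
\end{equation}

\emph{The squeeze.} If $0<J(\rho)<J_*$, choose $J(\rho')>J(\rho)>J(\rho'')$ close together. With high probability, both $\xi_0$ and $\xi_0^\rho$ lie between $\xi_0^{\rho'}$ and $\xi_0^{\rho''}$ on $[1,k]$. Then \eqref{eq:lip} proves the convergence. If $J(\rho)=J_*$, use as the lower bound the process started empty at $-T$, which converges to $\xi_0^{\rho_*}$. If $J(\rho)=0$, use the process started full as the upper bound.

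For the last assertion, apply the result to a step family.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:class} and~\ref{thm:conv}}\label{sub:proofs}

We first check that a half-line process with initial density $\lambda$ has terminal current $J(\Phi(\lambda))$. Match the heights at bond $0$ at the initial time.
\begin{itemize}
\item If $\lambda>1-\rho_*$, the initial height differs from that of $\xi^\lambda$ by $o(T)$ on any window of length $O(T)$. By (M) and (F), the boundary flows differ by $o(T)$.
\item If $\lambda\le1-\rho_*$, the same argument bounds the flow from below by that of $\xi^{\rho'}$ for each $\rho'>1-\rho_*$, up to $o(T)$. Let $\rho'\downarrow1-\rho_*$ and use \eqref{eq:cap}.
\end{itemize}

Now let $\xi^{k,\rho}$ denote the solution of Lemma~\ref{lem:exist} for the rates of the $k$th threshold. In both cases of Theorem~\ref{thm:conv}, Proposition~\ref{prop:key} shows that the $k$th threshold converges in probability to $\xi_0^{k,\Phi_k(\lambda_k)}$.

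Let $\rho_1\le\dots\le\rho_r$ with $\rho_k\in\mathcal D_k$, and start from the product measure with these densities. Since $\Phi_k(\rho_k)=\rho_k$, the limits are $\xi_0^{k,\rho_k}$, and they are nested. They define a stationary measure $\mu^{\rho_1,\dots,\rho_r}$ with the required densities. It is ergodic, hence extremal, because it is a function of the clocks. This proves Theorem~\ref{thm:conv}, and part (i) gives uniqueness.

Conversely, let $\mu$ be an extremal stationary measure. By the ergodic theorem, its $k$th threshold has a constant current. This current equals $J(\rho_k)$ for some $\rho_k\in\mathcal D_k$. By Proposition~\ref{prop:key}, the threshold equals $\xi^{k,\rho_k}$. The thresholds are nested, so the $\rho_k$ are ordered and $\mu=\mu^{\rho_1,\dots,\rho_r}$. \qed

\section{Signed engines and stationarity}\label{sec:engine}

The double-row architecture and the plan of commuting it with the dynamics come from \cite{ANP,BT}. We verify the commutation directly for the generator, without fusion or analytic continuation. The bulk identity below is the infinitesimal form of the Yang--Baxter equation, and it is close to the relations in \cite{PEM,Mar}. Throughout, $\rho=\rho_m$.

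\subsection{Services as Hecke elements}

Write a carrier with $M$ elements as a word $G$, in any order, and put the input $i$ to its left. Apply $\sT_1\cdots\sT_M$. The last letter exceeds $a$ with probability $\one\{i>a\}q^{\#\{G\le a\}}$. This is the law of the color emitted by a service, and the other letters form the new carrier. In the same way, a return service is $\sT_M\cdots\sT_1$ applied to $(G,i)$, and it emits the first letter.

Define $\sK_0=1$ and $\sK_{M+1}=\sF\sT_1\cdots\sT_M\sK_M$. Also put
\[
\mathsf W=(\sT_2\cdots\sT_{M+1})(\sT_1\cdots\sT_M),\qquad
\mathsf C=\sT_1\cdots\sT_M\,\sK_M\,\sT_M\cdots\sT_1 .
\]
The kernel $\sK_M$ sends $(1,\dots,M)$ to $(-M,\dots,-1)$. The criterion (H2) gives
\begin{equation}\label{eq:hecke}
\sT_1\mathsf W=\mathsf W\sT_{M+1},\qquad
\sT_x\sK_M=\sK_M\sT_{M-x}\quad(1\le x<M),\qquad
\sF\mathsf C=\mathsf C\sF .
\end{equation}

These identities have the following meanings.
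\begin{itemize}
\item Two consecutive services commute with $\sT$ acting on the two sites.
\item The law of the multiset produced by $\sK_M$ does not depend on the order of the input word. Indeed, $\sT_x$ preserves multisets and exchanges an increasing pair surely. So $\sK_M$ is the boundary stage of Definition~\ref{def:engine}, before the copies of $m$ are added, and the choices made there do not matter.
\item The sequence ``usual service, reflection by $\sK$, return service'' commutes with $\sF$.
\end{itemize}

We need two more identities. Consider adjacent sites of the usual row, exactly one of which is served. Let $\mathsf A$ and $\mathsf B$ give the emitted inner color and the new carrier when the served site is the left one and the right one, respectively. As Hecke elements they are $\sT_1\cdots\sT_{M+1}$ and $\sT_2\cdots\sT_{M+1}$.

Next consider site $1$. Let $\mathsf Q$ absorb the input and then apply $\sK$. Let $\mathsf P$ serve the input, apply $\sK$ to the carrier, and then add the emitted color to it. By the definitions,
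\begin{equation}\label{eq:AB}
\mathsf A=\sT\mathsf B,\qquad\mathsf Q=\sF\mathsf P .
\end{equation}
The statements about the usual row have mirror images for the return row, obtained by reversing both space and the order of colors.

\subsection{Finite commutation relation}

Let $\mathcal L_N$ be the generator restricted to $[1,N]$. Let $\chi_x$ and $\chi'_x$ be the indicators that site $x$ is not served in the usual row and in the return row. Multiplying a kernel by one of them restricts it to that event.

\begin{proposition}\label{prop:comm}
We have $\eng^N_m\mathcal L_N-\mathcal L_N\eng^N_m=(\chi'_N-\chi_N)\eng^N_m$.
\end{proposition}

\begin{proof}
\emph{The bulk.} Let $\mathsf U$ be the usual row on sites $x,x+1$, as a kernel that also acts on the carrier. We claim that
\begin{equation}\label{eq:bulk}
p(\mathsf U\sT-\sT\mathsf U)=(\chi_x-\chi_{x+1})\mathsf U .
\end{equation}
If neither site is served, both sides vanish. If both are served, they vanish by \eqref{eq:hecke}. Otherwise, after dividing by $\rho\bar\rho$, the components with outputs $(v,m)$ and $(m,v)$ read
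\[
p(q\mathsf B-\sT\mathsf A)=-\mathsf A,\qquad
p\bigl(\mathsf A+(1-q)\mathsf B-\sT\mathsf B\bigr)=\mathsf B .
\]
Both follow from \eqref{eq:AB} and (H1). The return row satisfies \eqref{eq:bulk} with $\chi'_{x+1}-\chi'_x$ on the right.

\emph{The boundary.} Let $\mathsf M$ consist of the usual row at site $1$, the boundary stage, and the return row at site $1$. We claim that
\begin{equation}\label{eq:bdry}
\alpha(\mathsf M\sF-\sF\mathsf M)=(\chi'_1-\chi_1)\mathsf M .
\end{equation}
Fix the final number $n$ of copies of $m$ in the return carrier. The component with an inner output is $\rho^2q^nw_n\mathsf C$, so both sides vanish on it by \eqref{eq:hecke}.

For the other components, put
\[
x=\rho\bar\rho\,w_n,\qquad y=\bar\rho^2w_{n-1},\qquad z=\rho^2(1-q^{n+1})w_{n+1}.
\]
By \eqref{eq:AB}, the component of $\mathsf M$ with output $-m$ is $x\mathsf P+y\mathsf Q=(x+y\sF)\mathsf P$. The component with output $m$ is $z\mathsf P+x\mathsf Q=(z+x\sF)\mathsf P$. The corresponding components of the right side of \eqref{eq:bdry} are $x\mathsf P$ and $-x\sF\mathsf P$. So it suffices to check that
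\begin{align*}
\alpha(z+x\sF)+(\alpha-\gamma)(x+y\sF)-\alpha\sF(x+y\sF)&=x,\\
\gamma(x+y\sF)-\alpha\sF(z+x\sF)&=-x\sF .
\end{align*}
By (H1), each equation reduces to $\alpha z=(1-\alpha+\gamma)x+\gamma y$, which is \eqref{eq:rec}.

Summing \eqref{eq:bulk}, its mirror image, and \eqref{eq:bdry}, the factors telescope to $\chi'_N-\chi_N$.
\end{proof}

\subsection{Infinite engine: stabilization and stationarity}

Call a configuration \emph{$m$-good} if its colors satisfy $|a|\le m$ and, for $1\le k\le m$, the fractions of $[1,x]$ occupied by the colors $\ge k$ and by the colors $\le-k$ both tend to $\bar\rho_k$. The queue bound in the next proof follows \cite[Lemma~4.12]{BT}.

\begin{lemma}\label{lem:stab}
On an $(m-1)$-good input, the kernels $\eng_m^N$ converge locally to a kernel $\eng_m$. For each value of $n$, the output is almost surely $m$-good.
\end{lemma}

\begin{proof}
Copies of $m-1$ in the usual carrier never affect a service. If they are removed first at the boundary, they become copies of $-(m-1)$, which never affect a return service. So they may be ignored.

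Fix $a\le m-2$. Let $G_a(x)$ count the elements $\le a$ in the usual carrier at bond $x$, and put $e_x=\one\{\eta_x\le a\}$. Then
\[
G_a(x-1)=\begin{cases}G_a(x)+e_x&\text{without service},\\
G_a(x)-(1-e_x)\one\{R_x\le G_a(x)\}&\text{with service}.\end{cases}
\]
This update is monotone. With common randomness, $G_a(x)$ is therefore nondecreasing in $N$.

The $e_x$ have density less than $\rho$. Choose $B$ so that this density is less than $\rho(1-q^B)$. Let $s_x$ indicate a service with $R_x\le B$. Then $G_a(x-1)\le\max(B,G_a(x)+e_x-s_x)$, so
\[
G_a(x)\le B+\sup_{y\ge x}\sum_{x<z\le y}(e_z-s_z).
\]
The partial sums have negative linear drift. Hence the right side is almost surely finite and is $o(x)$. This proves the convergence. It also shows that the usual row preserves the densities of the colors $<m-1$. The color $m$ has density $\bar\rho$.

In the input of the return row, the colors $>-(m-1)$ have density $\rho_{m-1}$ if $m\ge2$, and $\bar\rho_1$ if $m=1$. This is less than $\rho$. The same bound, read from left to right, shows that their number in the return carrier is $o(x)$. So their densities are preserved, while the color $-m$ has density $\bar\rho$.
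\end{proof}

The carriers of \cite{BT} obey the same bound for every $\alpha$. This argument therefore also confirms the densities of their measures.

\begin{proposition}\label{prop:stat}
Let $\nu$ be a stationary finite signed measure concentrated on $(m-1)$-good configurations. Then $\nu\eng_m$ is stationary.
\end{proposition}

\begin{proof}
Let $f$ depend on $[1,k]$, let $N>k+1$, and put $F_N=\eng^N_mf$. Since $\nu(\mathcal LF_N)=0$, Proposition~\ref{prop:comm} gives
\begin{equation}\label{eq:err}
\nu\eng_m^N(\mathcal Lf)=-p\,\nu\bigl((\sT_N-1)F_N\bigr)+\nu\bigl((\chi'_N-\chi_N)\eng_m^Nf\bigr).
\end{equation}

Fix a good input $\eta$ and the value of $n$. The first term compares two runs that differ in the input at site $N$. The indicator $\chi'_N$ does not affect $f$ and has the same mean as $\chi_N$. So the second term compares runs with and without a usual service at $N$.

In all these runs, the carrier at bond $N-1$ is contained in the multiset $\{\eta_N,\eta_{N+1}\}$. By monotonicity, their counts $G_a(k)$ lie between those of two extreme runs. One is the $(N-1)$-site engine. The other is the $(N+1)$-site engine, conditioned on having no usual service at $N$ and $N+1$. This condition has probability $\bar\rho^2$. The two extreme runs therefore differ with probability at most
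\[
\bar\rho^{-2}\,\PP\bigl(G_a^{N+1}(k)\ne G_a^{N-1}(k)\text{ for some }a\le m-2\bigr),
\]
where superscripts indicate the number of sites. This tends to zero by Lemma~\ref{lem:stab}.

By dominated convergence, \eqref{eq:err} gives $\nu\eng_m(\mathcal Lf)=0$. Cylinder functions form a core for $\mathcal L$, so $\nu\eng_m$ is stationary.
\end{proof}

By induction, $\nu=\nu^{\rho_1,\dots,\rho_r}$ is a stationary signed measure of total mass one, concentrated on $r$-good configurations. Let $P_t$ be the semigroup. Then $|\nu|\le|\nu|P_t$, and the two sides have the same mass. So $|\nu|$ and the positive and negative parts of $\nu$ are stationary.

\subsection{Uniqueness}

A \emph{$\rho$-solution} is a stationary solution of the mirror process with density $\rho$ on both halves. If a stationary law of the reflecting process has the densities in Theorem~\ref{thm:engine}, then its threshold $\one\{\eta<k\}$ on $\mathbb Z^*$ is a $\rho_k$-solution. In particular, the normalization of $|\nu^\rho|$ gives a $\rho$-solution for each $\rho\in(1-\rho_*,1)$.

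The measure $|\nu^\rho|$ is dominated by the output of the engine with weights $|w_n|$. Under that measure, the sites of color $-1$ form a Bernoulli process. Lemma~\ref{lem:regular}, applied to the negative half, shows that this $\rho$-solution has current $J(\rho)$. By (M) and (F), every $\rho$-solution has the same heights up to $o(T)$. Hence every $\rho$-solution satisfies, in $L^1$ and for $x,y=O(T)$,
\begin{equation}\label{eq:lln}
h(x,0)-h(y,-T)=TJ(\rho)+\rho(y-x)+o(T).
\end{equation}

\begin{proposition}\label{prop:mirror}
Let $\sigma$ be the mirror process started at time $-T$ from the step at $n$. Suppose that $n/T\to2\rho-1$ with $1-\rho_*<\rho<1$. Then $\sigma_0\to\zeta_0$ locally in probability for every $\rho$-solution $\zeta$. Moreover, $\PP(\zeta_0(x)=1)$ is continuous in $\rho$.
\end{proposition}

\begin{proof}
Let $\zeta'$ be a $\rho'$-solution, where $\rho'\in(1-\rho_*,1)$ and $\rho'\ne\rho$. Normalize all heights to vanish at $(n,-T)$. Then $D(x)=h^\sigma(x,0)-h^{\zeta'}(x,0)\ge0$.

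We also have $h^\sigma\ge h^\zeta$. So \eqref{eq:lln} gives
\[
D(0)\ge(\rho-\rho')^2T-o(T).
\]
At $x_*=n-\lfloor(2\rho'-1)T\rfloor$, the bounds \eqref{eq:upper} and \eqref{eq:lln} give $\EE D(x_*)=o(T)$.

Fix $k$. If $\rho'>\rho$, then $x_*/T$ has a negative limit. With high probability $D(x_*)<D(-k-1)$, so some site to the left of $-k$ has $\sigma_0<\zeta'_0$. By (X), $\sigma_0\le\zeta'_0$ on $[-k,k]$. If $\rho'<\rho$, the same argument gives $\sigma_0\ge\zeta_0'$ on $[-k,k]$. Inserting a step between two solutions, we see that solutions with different densities are almost surely ordered.

Fix a site $x$. Let $f^-(\rho)$ and $f^+(\rho)$ be the infimum and supremum of $\PP(\zeta_0(x)=1)$ over all $\rho$-solutions. We have shown that $f^+(\rho')\le f^-(\rho'')$ for $\rho'<\rho''$. Hence $f^-=f^+$ outside a countable set.

The signed measure $\nu^\rho$ is an affine combination of laws of $\rho$-solutions. So wherever $f^-=f^+$, both equal the corresponding marginal of $\nu^\rho$. This marginal is continuous in $\rho$, by \eqref{eq:gen}. By monotonicity, $f^-=f^+$ everywhere, and this function is continuous.

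Finally, with high probability both $\sigma_0(x)$ and $\zeta_0(x)$ lie between the values of solutions with densities $\rho\pm\varepsilon$. These two values differ with probability $f^+(\rho+\varepsilon)-f^-(\rho-\varepsilon)$. Let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:engine}]
By Proposition~\ref{prop:mirror}, the $\rho$-solution is unique and is a function of the clocks. A configuration of the reflecting process is determined by its thresholds on $\mathbb Z^*$. So at most one stationary probability measure has the stated densities. The positive and negative parts of $\nu^{\rho_1,\dots,\rho_r}$ are both multiples of it, and the total mass is one.
\end{proof}

\section{Boundary correlations}\label{sec:two}

Let $\gamma=0$. Write $\lambda=\rho_1$, $\rho=\rho_2$, $\omega=\bar\rho/\rho$ and $\beta=(1-\alpha)/\alpha$. Let $P(a,a')$ be the two-site law of $\nu^{\lambda,\rho}$, and let $Y$ be its restriction to pairs of inner colors $\{-1,0,1\}$. We find linear relations for $P$ and solve them, so no queue-length distribution is needed.

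\begin{lemma}\label{lem:rel}
For $k\ge-1$,
\begin{equation}\label{eq:U}
\PP(\eta_1=-2,\eta_2>k)=\bar\rho\Bigl[\PP(\eta_2>k)+(1-q)\bigl(\rho\,\PP(\eta_1>k)-\PP(\eta_1,\eta_2>k)\bigr)\Bigr].
\end{equation}
Let $A_2$ and $A_3$ be the first marginals of $Y\sF\sT$ and $Y\sT\sF\sT$. For inner $a$,
\begin{equation}\label{eq:V}
P(2,a)=\beta P(-2,a)+\omega A_2(a),\qquad
P(a,2)=q\beta P(a,-2)+\omega A_3(a).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the return row serves only site $2$. By the mirror images of \eqref{eq:hecke} and \eqref{eq:AB}, the emitted color has the law of the first letter of $\eta\sT$, where $\eta$ is the output when both sites are served. This letter exceeds $k$ with probability $\one\{\eta_2>k\}+(1-q)\one\{\eta_1>k\ge\eta_2\}$. The event $\eta_2=-2$ has probability $\bar\rho$ and is independent of $\eta_1$. So the left side $\Pi$ of \eqref{eq:U} satisfies
\[
\Pi=\omega\Bigl[\PP(\eta_2>k)-\Pi+(1-q)\bigl(\PP(\eta_1>k\ge\eta_2)-\bar\rho\,\PP(\eta_1>k)\bigr)\Bigr].
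\]
This gives \eqref{eq:U}.

Let $y$ be the output of the second engine on sites $1,2$, given that $n=0$ and that both rows serve both sites. By \eqref{eq:hecke}, the map from the input to $y$ commutes with $\sT$ and $\sF$. Let $a_0,a_1,a_2,a_3$ be the laws of the first letters of $y$, $y\sT$, $y\sF\sT$ and $y\sT\sF\sT$.

Suppose that exactly one of the two outputs is inner. Its law is as follows.
\begin{itemize}
\item If it is at site $1$ and the usual row serves both sites, its law is $a_0$.
\item If it is at site $2$ and the usual row serves both sites, its law is $a_1$, as in the first paragraph.
\item If it is at site $2$ and the usual row serves only site $2$, then $\mathsf Q=\sF\mathsf P$ reduces us to the previous case with $\sF$ applied to the input. Its law is $a_2$.
\item If it is at site $1$ and the usual row serves only site $1$, then $\mathsf A=\sT\mathsf B$ reduces us to the previous case with $\sT$ applied to the input. Its law is $a_3$.
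\end{itemize}

A return carrier with $n$ copies of $2$ passes over all of them with probability $q^n$. With $b=\beta\omega$, formula \eqref{eq:gen} gives
\[
\sum w_nq^n=1-b,\qquad \sum w_nq^{2n}=(1-b)(1-qb),\qquad \sum w_n(1-q^n)q^{n-1}=b(1-b).
\]
Put $c=\rho^4(1-b)$. Summing over the service patterns, we find that $Y$ is $c(1-qb)$ times the law of $y$, and
\begin{align*}
P(\cdot,-2)&=c\,\omega(a_0+\omega a_3),& P(\cdot,2)&=c\,(qb\,a_0+\omega a_3),\\
P(-2,\cdot)&=c\,\omega(a_1+q\omega a_2),& P(2,\cdot)&=c\,(b\,a_1+\omega a_2).
\end{align*}
Eliminating $a_0$ and $a_1$ gives \eqref{eq:V}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By Theorem~\ref{thm:engine}, $\operatorname{sgn}\eta$ has law $\nu^\lambda$. So the negative sites form a Bernoulli process of density $\bar\lambda$, and the event $\eta_2<0$ is independent of $\operatorname{sgn}\eta_1$. In the same way, the sites of color $-2$ are Bernoulli of density $\bar\rho$, and the event $\eta_2=-2$ is independent of $\eta_1$. This gives the one-site marginals and the first two formulas. It also gives
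\begin{equation}\label{eq:ind}
\PP(\operatorname{sgn}\eta_1=a,\ \eta_2=-1)=\delta\,\PP(\operatorname{sgn}\eta_1=a),
\end{equation}
where $\PP(\operatorname{sgn}\eta_1=a)$ equals $\bar\lambda$, $\lambda-j_1$, $j_1$ for $a=-1,0,1$.

Taking $k=-1,0,1$ in \eqref{eq:U} and using \eqref{eq:BT}, we get
\[
P(-2,-1)=\bar\rho\delta\phi,\qquad \PP(\eta_1=-2,\eta_2\ge i)=\bar\rho j_i\tau\quad(i=1,2).
\]
This gives the third and fourth formulas. The analogue of \eqref{eq:U} for $\nu^\lambda$ gives
\[
\PP(\eta_1\le-1,\eta_2\ge1)=\bar\lambda j_1\bigl(\tau-(1-q)\delta\bigr).
\]
Subtracting, we obtain
\[
B:=\PP(\eta_1=-1,\eta_2\ge1)=\delta j_1\bigl(\tau-(1-q)\bar\lambda\bigr).
\]

Next, \eqref{eq:ind} gives
\begin{align*}
A_2(-1)&=Y(-1,-1)+Y(1,-1)+qY(0,-1)\\
&=\delta\bigl(\phi+(1-q)j_1\bigr)-P(-2,-1)-P(2,-1).
\end{align*}
Substituting in the first relation of \eqref{eq:V} yields
\[
P(2,-1)=\delta(j_2\phi+\bar\theta j_1),\qquad
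A_2(-1)=\delta\bigl(\phi(\rho-j_2)+(1-q)\rho j_1\bigr).
\]
This gives the fifth formula. Finally,
\begin{align*}
A_3(-1)&=q\sum_{|a|\le1}Y(-1,a)+(1-q)\bigl(Y(-1,1)+A_2(-1)\bigr)\\
&=q\rho\delta+(1-q)\bigl(B+A_2(-1)\bigr)-P(-1,2).
\end{align*}
Since $P(-1,-2)=\bar\rho\delta$, the second relation of \eqref{eq:V} gives
\[
P(-1,2)=q\delta j_2+\bar\theta\bigl(B+A_2(-1)\bigr).
\]
Adding $P(-2,2)=\bar\rho j_2\tau$ proves the last formula. The probabilities for one engine were obtained along the way.
\end{proof}

\section{Application: speeds of colored particles in half-space}\label{sec:speed}

\subsection{Convergence in law}

By (H3), the vector $(X_i(T))_i$ has the law of $(\eta_T(i))_i$. The threshold $\one\{\eta_T\le n\}$ is a mirror process started from the step at $n$. Apply Proposition~\ref{prop:mirror} simultaneously with $n=\lfloor u_kT\rfloor$ for $1\le k\le r$. With the notation of Theorem~\ref{thm:speed}, this gives
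\begin{equation}\label{eq:weak}
\bigl(\operatorname{sgn}(X_i(T))\cdot\#\{k:|X_i(T)|>u_kT\}\bigr)_{i\ge1}\Longrightarrow\nu^{\rho_1,\dots,\rho_r}.
\end{equation}
The one-site marginals of the limit are continuous in the $u_k$.

Take $r=1$ and write $\rho=\rho_1$. As $\rho\uparrow1$, the measure $\nu^\rho$ tends to the all-zero configuration. So by Fatou's lemma,
\begin{equation}\label{eq:edge}
\PP\bigl(\liminf_{t}|X_i(t)|/t\ge1\bigr)=0.
\end{equation}

Suppose that $\hat\alpha>0$. Then $a_++a_->0$, so $w_n\ge0$ by \eqref{eq:rec}. As $\rho\downarrow1-\rho_*$, we have $a_+\omega\uparrow1$, and each $w_n$ tends to zero. The return carrier has at least $n-i+1$ copies of $1$ when it reaches site $i$. Hence
\[
\nu^\rho(\eta_i=0)\le\sum_{n<i}w_n+\sum_{n\ge i}w_nq^{n-i+1}\longrightarrow0 .
\]
Therefore
\begin{equation}\label{eq:gap}
\PP\bigl(\limsup_{t}|X_i(t)|/t\le\hat\alpha\bigr)=0\qquad\text{if }\hat\alpha>0.
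\end{equation}

\subsection{The height function in the rarefaction fan}

On the positive half, $\one\{\eta_t<0\}$ is the half-line process started empty. Let $h$ be its height function, with $h(\cdot,0)=0$. Let $\mathcal G_t$ be the event that
\[
|h(x,t)-tg(x/t)|\le t^{0.92}\qquad\text{for all }\hat\alpha t\le x\le t .
\]

\begin{lemma}\label{lem:fan}
We have $\PP(\mathcal G_t^c)\le Ct^{-0.04}$.
\end{lemma}

\begin{proof}
Fix $x$ in this range and put $\rho=(1-x/t)/2\le\rho_*$. Let $h'$ be the height of the stationary Bernoulli process with injection rate $\alpha_\rho\le\alpha$, normalized by $h'(0,0)=0$. By (M), $h\ge h'$. Lemma~\ref{lem:bern} gives $\EE|h'(x,t)-tg(x/t)|\le C\sqrt t$. The bound \eqref{eq:upper} gives $\EE h(x,t)\le tg(x/t)+Ct^{4/5}$. Together these imply
\[
\EE|h(x,t)-tg(x/t)|\le Ct^{4/5}.
\]
Apply Markov's inequality on a grid of mesh $t^{0.92}/4$, which has $O(t^{0.08})$ points. Both functions are $1$-Lipschitz in $x$, so the claim follows.
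\end{proof}

\subsection{Almost sure convergence}

We follow the scheme of \cite{ACG}. We place many weaker particles beside the tagged one, and use the ordering argument of Rezakhanlou \cite{Rez}. Lemmas~\ref{lem:bern} and~\ref{lem:fan} replace the exact formulas used in \cite{ACG}.

\begin{lemma}\label{lem:one}
Fix $i\in\mathbb Z^*$ and a compact interval $K\subset(\hat\alpha,1)$. For every sufficiently small $\kappa>0$, and $S'=(1+\kappa)S$,
\[
\PP\Bigl(\frac{X_i(S)}S\in K,\ \Bigl|\frac{X_i(S')}{S'}-\frac{X_i(S)}S\Bigr|>2S^{-0.02}\Bigr)\le CS^{-0.04}.
\]
\end{lemma}

\begin{proof}
Call the colors $<i$ first-class particles, and let $h_i(x,t)$ be their number to the right of bond $x$. Then $|h_i-h|\le|i|$. Condition on a configuration at time $S$ in $\mathcal G_S$ with $X_i(S)=vS$ and $v\in K$.

Let $W$ be the window of radius $(3c_0+3)\kappa S$ around $vS$. For small $\kappa$, it lies in $(\hat\alpha S,S)$. By (F), up to an exponentially small error probability, the heights and positions used below are determined inside $W$. So we may continue the process as an ASEP on $\mathbb Z$.

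Put $M=\lceil S^{0.94}\rceil$. Declare the $M$ nearest colors $>i$ to the left of $X_i(S)$ to be third-class particles. This does not affect the motion of color $i$, which is the second-class particle. On $\mathcal G_S$, these $M$ particles lie within distance $CM$ of $vS$. Let $\tilde h$ count the particles of all three classes to the right of a bond. Then $\tilde h-h_i$ counts the $M+1$ particles of the second and third classes.

Put $v'=v-S^{-0.02}$, $\rho'=(1-v')/2$ and $\Lambda(x,t)=tJ(\rho')-\rho'x$. In the fan,
\[
tg(x/t)-\Lambda(x,t)=\frac{(x-v't)^2}{4t}.
\]
For $x\ge vS-CM$ and $t=S$, this is at least $S^{0.96}/16\ge M$ when $S$ is large. For $x<vS-CM$, we have $\tilde h\ge h_i+M$. Hence, throughout $W$,
\[
\tilde h(x,S)\ge\Lambda(x,S)+M-2S^{0.92}.
\]

Start a stationary Bernoulli process of density $\rho'$ at time $S$, with height matched to $\Lambda$ at $vS$. Outside an event of probability $CS^{-0.04}$, its height is within $S^{0.92}$ of $\Lambda$ on $W$ at time $S$, and also at the point $(v'S',S')$. This follows from Kolmogorov's inequality and Lemma~\ref{lem:bern}. By (M),
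\[
\tilde h(v'S',S')\ge\Lambda(v'S',S')+M-4S^{0.92}.
\]
On $\mathcal G_{S'}$, we also have $h_i(v'S',S')\le\Lambda(v'S',S')+3S^{0.92}$. So at least $M/2$ of the $M+1$ particles lie to the right of $v'S'$ at time $S'$.

Now condition on the trajectories of $h_i$ and $\tilde h$. Rank the $M+1$ particles $0,\dots,M$ from the right. The rank of color $i$ starts at $0$. While the particles of ranks $j$ and $j+1$ are adjacent, it moves from $j+1$ to $j$ at rate $p$, and from $j$ to $j+1$ at rate $qp$. The measure with weights $q^j$ is invariant under each of these moves and dominates $\delta_0$. So the final rank equals $j$ with probability at most $q^j$. It is therefore less than $M/2$, except with exponentially small probability. In that case color $i$ lies to the right of $v'S'$.

For the upper bound, exchange particles with holes and left with right inside $W$. Explicitly, remove the $M$ nearest first-class particles to the right of $X_i(S)$, match heights on the left, and use the tangent at $v+S^{-0.02}$. These particles lie within $CM$ of $vS$, because the density in the fan is bounded below near $K$. The rest of the argument is unchanged.
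\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
The jumps of $X_i$ have bounded size and bounded rate. So almost surely the limit points of $X_i(t)/t$ form a compact interval. Let $S_n=(1+\kappa)^n$. For large $n$, the oscillation of $X_i(t)/t$ over $[S_n,S_{n+1}]$ is at most $C\kappa$.

Apply Lemma~\ref{lem:one} and the Borel--Cantelli lemma for all rational $K$ and all small rational $\kappa$. Almost surely, for large $n$, the sequence $X_i(S_n)/S_n$ changes by at most $2S_n^{-0.02}$ at each step that starts in $K$. These bounds are summable.

Suppose that the limit points contain an interval $K\subset(\hat\alpha,1)$ of positive length. For small $\kappa$, the sequence visits the middle third of $K$ infinitely often. After a late visit it stays close to the visited point forever. Then $X_i(t)/t$ cannot approach the endpoints of $K$, a contradiction. Since $X_{-i}=-X_i$, the same holds for intervals in $(-1,-\hat\alpha)$.

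So the set of limit points is a single point, or it lies in one of $[-\hat\alpha,\hat\alpha]$, $[1,\infty)$ and $(-\infty,-1]$. By \eqref{eq:edge} and \eqref{eq:gap}, the limit $U_i$ exists and has the stated range. By the continuity noted after \eqref{eq:weak}, $U_i$ has no atom at $\pm u_k$. Hence \eqref{eq:weak} gives the law of the speed process.
\end{proof}

\appendix
\section{The full two-speed distribution for TASEP}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
Let $q=\gamma=0$ and $\hat\alpha<u<v<1$. Put $\lambda=(1+u)/2$ and $\rho=(1+v)/2$. By Theorems~\ref{thm:two} and~\ref{thm:speed} and \eqref{eq:BT},
\begin{align*}
\PP(U_1>u,U_2>v)&=j_2^2+(j_1-j_2)j_1\rho\bar\rho,\\
\PP(U_1>v,U_2>u)&=j_1j_2\rho+j_1^2\bar\rho,\\
\PP(U_1<-u,U_2<-v)&=\bar\lambda\bar\rho,\\
\PP(U_1<-v,U_2<-u)&=\bar\rho^2+\bar\lambda\bar\rho(\rho-\lambda),\\
\PP(U_1>u,U_2<-v)&=j_1\bar\rho,\\
\PP(U_1>v,U_2<-u)&=j_2\bar\rho+\bar\lambda\bar\rho(\rho^2-\lambda^2)/\alpha,\\
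\PP(U_1<-v,U_2>u)&=j_1\bar\rho(\alpha+\rho),\\
\PP(U_1<-u,U_2>v)&=j_2\bar\rho(\alpha+\rho)+\bar\lambda\bar\rho(\rho^2-\lambda^2)(\alpha+\lambda+\rho-1)/\alpha .
\end{align*}
Applying $\partial_u\partial_v$ gives the densities at the following points.
\[
\renewcommand{\arraystretch}{1.7}
\begin{array}{c|c||c|c}
(u,v)&\frac{uv(v^2-u^2)}{8\alpha^2}&(v,u)&\frac{u(1+2v+3v^2-2u^2)}{16\alpha^2}\\
(-u,-v)&\frac14&(-v,-u)&\frac{v-u}4\\
(u,-v)&\frac u{4\alpha}&(v,-u)&\frac{(v-u)(2+3u+3v)}{16\alpha}\\
(-v,u)&\frac{u(\alpha+v)}{4\alpha}&(-u,v)&\frac{(v-u)(2\alpha+3\alpha(u+v)+2u^2+5uv+2v^2-1)}{16\alpha}
\end{array}
\]

The line densities on the diagonals are the limits of $P(\pm1,\pm1)/(v-u)$ as $u\uparrow v$. At $(v,v)$, $(-v,-v)$, $(v,-v)$ and $(-v,v)$, they are respectively
\[
\frac{v(1+v)^2(1-v^2)}{32\alpha^2},\qquad\frac{1-v^2}8,\qquad
\frac{v(1-v^2)}{8\alpha},\qquad\frac{v(\alpha+v)(1-v^2)}{8\alpha}.
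\]

For $\alpha\le1/2$, the one-site marginals leave no mass on the axes. For $\alpha>1/2$, put $n=\PP(U_1=0)=(2\alpha-1)/(4\alpha)$. Letting $u\downarrow0$ and subtracting from the one-site marginals gives
\begin{align*}
\PP(U_1>v,U_2=0)&=n\bar\rho(\rho^2+\tfrac14)/\alpha,\\
\PP(U_1<-v,U_2=0)&=n\rho\bar\rho,\\
\PP(U_1=0,U_2>v)&=\tfrac n{16}\bigl(4-2v^2-2v^3+v^2(1-v^2)/\alpha\bigr),\\
\PP(U_1=0,U_2<-v)&=n\bar\rho .
\end{align*}
Applying $-\partial_v$ gives the densities on the axes, in the same order:
\[
\frac{nv(3v+2)}{8\alpha},\qquad\frac{nv}2,\qquad
\frac{nv(2v^2+3\alpha v+2\alpha-1)}{8\alpha},\qquad\frac n2 .
\]
The remaining mass at the origin is $n/4$. These are the expressions in \cite[Conjecture~A.1]{BT}.
\end{proof}

\end{document}
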